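\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\EE{\mathbb{E}}
\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\FF{\mathbb{F}}
\newcommand\cA{\mathcal{A}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\ee{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\Hom}{Hom}

\title[Eigenstates of polynomials in free random variables]{Eigenstates of polynomials in free random variables: uniqueness via subordination and applications to random matrices and free group factors}
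\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an irreducible noncommutative polynomial in free semicircular or free Haar unitary variables lies in the left kernel of at most one state of the $C^*$-algebra of these variables. For an arbitrary nonzero polynomial, the kernels in all irreducible representations have finite total dimension. The polynomial need not be normal. We give two applications. First, strong convergence of a matrix model implies quantum unique ergodicity, for all eigenvectors and approximate eigenvectors. Second, every non-composite selfadjoint polynomial in free selfadjoint atomless variables generates a maximal abelian, maximal amenable subalgebra of the free group factor. This yields a von Neumann algebra version of Bergman's centralizer theorem.
\end{abstract}

\maketitle

\section{Introduction}

Operator-valued free probability gives an effective description of the eigenvalues of polynomials in large random matrices. Belinschi, Speicher, Treilhard and Vargas \cite{BSTV} computed the distribution of expressions such as $dcd+d^2cd^2$, for free $c$ and $d$, by passing to matrices over the two algebras and using analytic subordination. This approach was extended to all selfadjoint polynomials in \cite{BMS} and to Brown measures in \cite{BSS}. For Gaussian matrices, convergence of the eigenvalues to the Brown measure was recently proved in \cite{Han,CKMYZ}.

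The present paper asks whether freeness also determines the \emph{eigenvectors}. Suppose that $C$ and $D$ are large matrices in generic position, and that $\psi$ is a unit eigenvector of $DCD+D^2CD^2$. Are the numbers $\langle C\psi,\psi\rangle$, $\langle CD\psi,\psi\rangle,\dots$ asymptotically functions of the eigenvalue alone? Convergence in distribution only controls their averages over a positive proportion of the eigenvectors.

There is a corresponding question about the limit. Let $\cA$ be the $C^*$-algebra of free variables $x_1,\dots,x_d$, and let $P$ be a polynomial in them. An \emph{eigenstate} of $P$ is a state $\varphi$ on $\cA$ with $\varphi(P^*P)=0$. How many are there? When the variables have no atoms, a nonzero $P$ has no kernel in the tracial representation \cite{Linnell,SS}. But $\cA$ is not of type I, and this says nothing about its other representations.

Our main result, Theorem \ref{poly}, is the following when the variables are semicircular or Haar unitary. If $P$ is irreducible as a polynomial and not invertible in $\cA$, then it has \emph{exactly one} eigenstate, namely
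\begin{equation}\label{formula}
\varphi_P(a)=\lim_{\ee\downarrow0}\frac{\tau\big(a(\ee+P^*P)^{-1}\big)}{\tau\big((\ee+P^*P)^{-1}\big)}.
\end{equation}
If $P$ is a product of $n$ irreducible polynomials, then
\begin{equation}\label{count}
\sum_{\pi\in\widehat{\cA}}\dim\ker\pi(P)\le n,
\end{equation}
where $\pi$ runs over the equivalence classes of irreducible representations. Uniqueness holds for arbitrary atomless laws whenever the irreducible polynomial $P$ has no inverse in $L^2$.

For the free group the question goes back to Paschke. He conjectured in \cite{Pa1} that a nonzero element of $\CC[\FF_d]$ has only finitely many pure eigenstates on $C^*_r(\FF_d)$, and treated polynomials in one generator. In \cite{Pa2} he conjectured uniqueness for each eigenvalue of a linear combination of the generators. We prove the second conjecture. We prove the first for irreducible elements, and for all elements if pure states are counted up to unitary equivalence. We do not decide whether a single term in \eqref{count} can exceed $1$.

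The first application answers the question about eigenvectors. In any strongly convergent matrix model, all approximate null vectors of an irreducible $P$ have the limiting statistics \eqref{formula} (Corollary \ref{que}). For a non-composite polynomial $Q$ in Wigner matrices, selfadjoint or not, this applies to $P=Q-z$ for all but finitely many $z$. Statements of this kind are known as quantum unique ergodicity or eigenstate thermalization. They were proved for a Wigner matrix in \cite{BY,CES}, and in a weak form for the bulk of non-composite selfadjoint polynomials in Wigner matrices in \cite{GHW}. Approximate eigenvectors of random regular graphs were described in \cite{BS}. Those works use the randomness of a particular model and obtain finer information about it. Our statement gives no rate, but it is deterministic and it includes spectral edges and non-normal polynomials.

The second application concerns the free group factor $L(\FF_d)$. Popa \cite{Popa} showed that the subalgebra of one generator is maximal amenable. The same is known for the radial subalgebra \cite{CFRW} and for linear combinations of semicircular elements in free products \cite{BP}. We prove it for \emph{every} non-composite selfadjoint polynomial $Q$ in free selfadjoint atomless variables (Theorem \ref{bergman}). Consequently the commutant of a nonconstant selfadjoint polynomial $f(Q)$ is $W^*(Q)$. This is the von Neumann algebra counterpart of Bergman's theorem \cite{Bergman} that the centralizer of $f(Q)$ in the free algebra is $\CC[Q]$. We also determine when two such subalgebras are unitarily conjugate.

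The proof replaces $P$ by a sum of projections which are free over $M_m(\CC)$. Irreducibility becomes a stability condition of the kind used for quivers \cite{King}. Stability bounds the subordination functions, through a comparison of determinant and capacity suggested by the work of Mai and Speicher \cite{MS}. A factorization on the Fock space, in the spirit of Lehner \cite{Lehner}, then shows that every null vector obeys a finite linear recursion. For free groups, representations built from such recursions were studied in \cite{FTS,KS}; the point here is that no other null vectors exist. We also use ideas from the theory of finitely correlated representations of Cuntz algebras \cite{DKS}, and the approach to maximal amenability through central states due to Boutonnet and Carderi \cite{BC} and Ozawa \cite{Ozawa}.

Section 2 proves uniqueness for sums of projections over arbitrary free algebras. Section 3 deduces the results on polynomials, random matrices and free group factors.

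\section{Null vectors of sums of operator-valued free random variables}

Let $\cM$ be a von Neumann algebra with a faithful normal tracial state $\tau$. Assume that it is generated by free separable unital $C^*$-subalgebras $\cA_1,\dots,\cA_d$, $d\ge2$. Put $\cA=C^*(\cA_1,\dots,\cA_d)$ and $\cM_j=\cA_j''$. On $M_m(\cM)$ we use the expectation $\EE=\mathrm{id}\otimes\tau$, the trace $\Tr$ with $\Tr1=m$, and the norm $\|a\|_2^2=\Tr a^*a$.

Let $\cU_j$ be the algebra of operators affiliated with $\cM_j$. The finitely generated right submodules of $\cU_j^m$ are the ranges of the projections in $M_m(\cM_j)$. They are closed under sums, intersections, images and kernels. Their dimension, the trace of the projection, obeys the usual rules of linear algebra. For such a module $K_j$ and a subspace $U\subseteq\CC^m$ we abbreviate $K_j\cap(U\otimes\cU_j)$ to $K_j\cap U$.

\begin{definition}
A \emph{configuration} $K$ is a nonzero finite-dimensional vector space $V$ with finitely generated submodules $K_j\subseteq V\otimes\cU_j$, $1\le j\le d$. A \emph{morphism} $K'\to K$ is a linear map $V'\to V$ which sends each $K_j'$ into $K_j$. We call $K$ \emph{stable} if
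$$
\delta_K(U):=(d-1)\dim U-\sum_j\dim(K_j\cap U)
$$
vanishes for $U=V$ and is strictly positive for all subspaces $U\ne0,V$.
\end{definition}

A tuple $p$ of projections $p_j\in M_m(\cA_j)$ defines the configuration $K_j=\ker p_j$ on $\CC^m$, and we call $p$ stable if $K$ is. This means that
\begin{equation}\label{stable}
\sum_j\Tr p_j=m,\qquad \sum_j\rk(p_jf)>\rk f
\end{equation}
for all projections $f\ne0,1$ in $M_m(\CC)$. Let $W_j$ be the range of $p_j$, and let $V_j\subseteq\CC^m$ be the smallest subspace with $W_j\subseteq V_j\otimes\cU_j$. Let $N$ be the kernel of the summation map $\iota\colon\bigoplus V_j\to\CC^m$. The \emph{dual} configuration lives on $N$ and is given by
$$
K^\flat_j=\{v\in N\otimes\cU_j\colon v_j\in W_j\}.
$$
A \emph{change of coordinates} $g\in GL_m(\CC)$ replaces $p_j$ by the range projection of $g^*p_jg$, which again lies in $M_m(\cA_j)$. It replaces $K_j$ by $g^{-1}K_j$ and preserves the isomorphism classes of $K$ and $K^\flat$.

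\begin{lemma}\label{schur}
A nonzero morphism of stable configurations is an isomorphism. In particular, endomorphisms of a stable configuration are scalar. If $p$ is stable and no $p_j$ equals $1$, then any $d-1$ of the spaces $V_i$ span $\CC^m$, and $K^\flat$ is stable.
\end{lemma}
\begin{proof}
Let $K'\to K$ be nonzero, with kernel $U$ and image $I$. Summing the inequalities $\dim(K_j\cap I)\ge\dim K_j'-\dim(K_j'\cap U)$ gives $\delta_K(I)\le-\delta_{K'}(U)$. Hence $U=0$, $I=V$, and all these inequalities are equalities.

Let $f$ be the projection onto $(\sum_{i\ne j}V_i)^\perp$. By \eqref{stable} it is $0$ or $1$, and $f=1$ would force $p_j=1$. Next, for $U\subseteq\CC^m$ we have $\delta_K(U^\perp)=\dim U-\sum\dim(W_j\cap U)$. Given $0\neq U\subseteq N$, let $U_j$ be its image in $V_j$. Then
\begin{align*}
\delta_{K^\flat}(U)&=\sum_j\big(\dim U_j-\dim(W_j\cap U_j)\big)-\dim U\\
&\ge\dim\sum_jU_j-\sum_j\dim(W_j\cap U_j)\ \ge\ \delta_K\Big(\big(\textstyle\sum_jU_j\big)^\perp\Big)\ \ge\ 0.
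\end{align*}
The last two inequalities are both equalities exactly when $U_j=V_j$ for all $j$. The first is then an equality exactly when $U=N$.
\end{proof}

\subsection{Analytic transforms}

Fix a stable tuple $p$. Put $Y=\sum p_j$ and, for $\ee>0$,
$$
G=\EE\big[(\ee+Y)^{-1}\big].
$$
The operator-valued subordination theorem \cite{Biane,V2000} says that, for $b\in M_m(\CC)$ with $\Im b>0$, the conditional expectation of $(b-Y)^{-1}$ onto $M_m(\cM_j)$ has the form $(b_j-p_j)^{-1}$ with $b_j\in M_m(\CC)$. Letting $b\to-\ee$, we see that the conditional expectation of $(\ee+Y)^{-1}$ is
$$
G_j=(\omega_j+p_j)^{-1},\qquad\omega_j\in M_m(\CC).
$$
The matrix $\omega_j$ is smooth in $\ee$. It satisfies $\omega_j\ge\ee$, because $(\ee+Y)^{-1}\le(\ee+p_j)^{-1}$. Since $G=\EE G_j\le\omega_j^{-1}$, also $\omega_j\le G^{-1}\le\ee+d$. Summing $\EE[p_j(\ee+Y)^{-1}]=1-\omega_jG$ over $j$ gives
\begin{equation}\label{sub}
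\sum_j\omega_j=\ee+(d-1)G^{-1}.
\end{equation}
We shall also use
\begin{equation}\label{det}
\Tr\log(\ee+Y)=\sum_j\Tr\log(\omega_j+p_j)+(d-1)\log\det G.
\end{equation}
Indeed, by \eqref{sub} both sides have derivative $\Tr G$, and both are $m\log\ee+o(1)$ as $\ee\to\infty$. For the semicircular analogue see \cite{Kargin,CKMYZ}.

Set $h_j=\omega_j^{-1}$, $B_j=p_j(1+p_jh_jp_j)^{-1}p_j$ and $k_j=\EE B_j$. Then $G_j=h_j-h_jB_jh_j$ and $p_jG_j=B_jh_j$. Thus $k_j=\omega_j-\omega_jG\omega_j$. This expression is unchanged when $\omega_j$ is replaced by $G^{-1}-\omega_j$, and by \eqref{sub} the latter matrix is at most $\omega_i$ for $i\ne j$. Furthermore $\Tr(p_jG_j)=\Tr p_j-\Tr B_j$ and $B_jh_jB_j\le B_j$. These observations give
\begin{equation}\label{k}
k_j\le\omega_i\ \text{ for all }i,j,\qquad\sum_j\Tr k_j=\ee\Tr G,\qquad\|p_jG_j\omega_j^{1/2}\|_2^2\le\Tr k_j.
\end{equation}
For an invertible matrix $h$ write $\cond h=\|h\|\|h^{-1}\|$.

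\begin{prop}\label{bounds}
There is $C<\infty$ such that, for $0<\ee\le1$ and all $j$,
$$
\cond G\le C,\qquad\ee\|h_j\|\Tr G\le C.
$$
In particular $\ee G\to0$ as $\ee\downarrow0$, so $Y$ has no kernel in $L^2(\cM)^m$.
\end{prop}
\begin{proof}
For $h>0$ in $M_m(\CC)$ put
$$
\Psi(h)=\sum_j\Tr\log(1+p_jhp_j)-\log\det h.
$$
We first show that an upper bound on $\Psi(h)$ bounds $\cond h$. By \eqref{stable}, lower semicontinuity and compactness, there is $\theta\in(0,1)$ with
$$
\sum_j\Tr1_{(\theta,\infty)}(p_jfp_j)\ge\rk f+\theta\qquad\text{for all projections }f\ne0,1.
$$
Now $\Psi(h)\ge\sum\Tr\log(p_jhp_j)-\log\det h$, where the logarithms are taken in the corners $p_j$. The right side is invariant under scaling, so to estimate it we may assume that the extreme eigenvalues of $h$ are $1$ and $e^L$. For $0<r<L$ let $f_r=1_{(e^r,\infty)}(h)$. Since $h\ge e^rf_r$,
$$
\sum_j\Tr1_{(\theta e^r,\infty)}(p_jhp_j)\ge\rk f_r+\theta.
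$$
Integrating over $r$ yields $\Psi(h)\ge\theta\log\cond h+m\log\theta$.

By concavity,
$$
\Tr\log(G^{-1}+p_j)\le\Tr\log(\omega_j+p_j)+\Tr(1-\omega_jG).
$$
Sum over $j$ and use \eqref{sub} and \eqref{det}. The result is $\Psi(G)\le\Tr\log(\ee+Y)+m$, which bounds $\cond G$.

Now take $h=\sum h_i$. By \eqref{k}, $\Tr(hk_j)\le dm$. So concavity gives
$$
\Tr\log(1+p_jhp_j)\le\Tr\log(1+p_jh_jp_j)+dm=\Tr\log(\omega_j+p_j)+\log\det h_j+dm.
$$
Put $a_j=1-G^{1/2}\omega_jG^{1/2}$, so that $a_j\ge0$ and $\sum a_j\le1$. By \eqref{det},
$$
\Psi(h)\le\Tr\log(\ee+Y)+d^2m-\log\Big(\det\Big(\sum_j(1-a_j)^{-1}\Big)\prod_j\det(1-a_j)\Big).
$$
Let $A$ be the block column $(a_j^{1/2})_j$ and let $\Delta=\bigoplus a_j$. Then $\sum(1-a_j)^{-1}\ge1+A^*(1-\Delta)^{-1}A$. Hence the argument of the last logarithm is at least $\det(1-\Delta+AA^*)$. A positive $d\times d$ block matrix is at most $d$ times its block diagonal, so $1-AA^*\le d(1-\Delta)$ and $1-\Delta+AA^*\ge1/d$. Thus $\cond h$ is bounded. It follows that $\|h\|\Tr k_j$ is bounded, and \eqref{k} gives the second estimate. Finally $G\le h_j$, so $\ee\|G\|^2\le C$.
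\end{proof}

\subsection{From subordination to the eigenstate}

A \emph{reduced word} is a product of centered elements of the $\cA_j$ in which neighbours come from different algebras. Let $q_j$ be the projection of $L^2(\cM)$ onto the closed span of the reduced words that begin in $\cA_j$. Put $e_j=1-q_j$ and $q_\Omega=1-\sum q_j$. Let $\cT$ be the $C^*$-algebra generated by $\cA$ and the $q_j$. Freeness gives
\begin{equation}\label{compress}
e_jae_j=\tau(a)e_j\qquad(a\in\cA_j).
\end{equation}
So, in any representation $H$ of $\cT$, the closed span of $\cA_je_jH$ is $L^2(\cM_j)\otimes e_jH$. In particular $a\xi$ makes sense for $a\in L^2(\cM_j)$ and $\xi\in e_jH$.

A \emph{null vector} of $p$ is a vector $\eta\in\CC^m\otimes H$ with $p_j\eta=0$ for all $j$. We write $H_\eta$ for the subrepresentation of $\cT$ generated by its entries. We call $p$ \emph{critical} if $\Tr G\to\infty$ as $\ee\downarrow0$. We call $p$ \emph{regular} if, for every $j$ and every $s\ge0$ in $M_m(\CC)$, the operator $s+p_j$ is invertible as soon as it has an inverse in $L^1$.

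\begin{theorem}\label{main}
Let $p$ be a stable tuple of projections $p_j\in M_m(\cA_j)$.
\begin{enumerate}
\item If $p$ is critical, exactly one state on $M_m(\cA)$ vanishes on all the $p_j$.
\item If $p$ is regular and not critical, then $\sum p_j$ is invertible.
\item Let $p$ and $p'$ be stable and critical, possibly of different sizes. Suppose that they have null vectors $\eta,\eta'$ in the same representation, with $H_\eta\not\perp H_{\eta'}$. Then one of $K,K^\flat$ is isomorphic to one of $K',K'^\flat$.
\end{enumerate}
\end{theorem}

The proof needs three lemmas. For vectors $\xi,\xi'$ with entries in $H$, let $[\xi,\xi']$ be the matrix of inner products $\langle\xi_\alpha,\xi'_\beta\rangle$, taken linear in $\xi$. The \emph{support} of $\xi$ is the range of $[\xi,\xi]$. If the entries lie in $e_jH$ and $A,B$ are matrices over $L^2(\cM_j)$, then \eqref{compress} gives
\begin{equation}\label{gram}
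[A\xi,B\xi']=\EE\big[A\,[\xi,\xi']\,B^*\big].
\end{equation}

\begin{lemma}\label{limit}
Let $p$ be stable, and critical or regular. After a change of coordinates there are matrices $c_j\ge0$ with $\sum c_j=1$, and $L_j\in M_m(L^2(\cM_j))$, with the following properties. Here $s_j=1-c_j$ and $R_j=L_jL_j^*$.
\begin{enumerate}
\item The operator $r_j=s_j^{1/2}L_j$ is a projection, $L_j=L_jr_j$ has range $K_j$, and $\EE L_j=s_j^{1/2}$. Moreover $R_js_jR_j=R_j$ and $\EE R_j\le1$.
\item If $\eta$ is a null vector, then $q_\Omega\eta=0$, the column $R_jv$ is square integrable for $v$ in the support of $e_j\eta$, and $\eta=R_je_j\eta$.
\item If $p$ is not critical, then $\EE R_j\ne1$ for some $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\hat\omega_j=G^{1/2}\omega_jG^{1/2}$, $\hat G_j=G^{-1/2}G_jG^{-1/2}$ and $g_\ee=(G/\|G\|)^{1/2}$. Then $\hat G_j\hat\omega_j\hat G_j\le\hat G_j$ and $\EE\hat G_j=1$. Choose a sequence $\ee\downarrow0$ along which $g_\ee\to g$, $\hat\omega_j\to s_j$, and $\hat G_j\hat\omega_j^{1/2}\to L_j$ weakly in $L^2$. By Proposition \ref{bounds} and \eqref{sub}, $g$ is invertible and $\sum(1-s_j)=1$. The change of coordinates will be $g$.

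Clearly $\EE L_j=s_j^{1/2}$ and $\EE R_j\le1$. By \eqref{k}, $\|p_jg_\ee\hat G_j\hat\omega_j^{1/2}\|_2^2\le m\ee$. So the range of $L_j$ lies in $g^{-1}K_j$. The operator $r_j$ is the weak limit of the positive contractions $\hat\omega_j^{1/2}\hat G_j\hat\omega_j^{1/2}$, whence
$$
\Tr s_j=\Tr r_j\le\rk r_j\le\rk L_j\le\dim K_j.
$$
Both ends sum to $(d-1)m$, so equality holds throughout. This proves (1). It also shows that $s_j^{1/2}$ is injective on $g^{-1}K_j$.

If $p$ is critical, then $\ee\|G_j\|\le\ee\|h_j\|\to0$ by Proposition \ref{bounds}. Otherwise $G$ and $\omega_j$ converge, and $\lim\omega_j+p_j$ has an inverse in $L^1$ by Fatou's lemma. By regularity, $\hat G_j$ then converges in norm to an invertible operator. This operator has expectation $1$ and dominates $R_j$. It differs from $R_j$ if $p_j\ne0$, which proves (3). In both cases $\ee\|G_j\|\to0$.

By \eqref{compress}, $(1-G_jG^{-1}e_j)^*G_j^{-1}(1-G_jG^{-1}e_j)=\omega_j+p_j-G^{-1}e_j$. Summing and using \eqref{sub}, we obtain the identity
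\begin{equation}\label{squares}
\ee+Y=G^{-1}q_\Omega+\sum_j(1-G_jG^{-1}e_j)^*\,G_j^{-1}\,(1-G_jG^{-1}e_j)
\end{equation}
in $M_m(\cT)$. For a unit null vector $\xi$ in the original coordinates it gives
$$
\|q_\Omega\xi\|^2\le\ee\|G\|\to0,\qquad\|\xi-g_\ee\hat G_jg_\ee^{-1}e_j\xi\|^2\le\ee\|G_j\|\to0.
$$
Hence the entries of $\eta=g^{-1}\xi$ lie in $L^2(\cM_j)\otimes e_jH$. Multiplying by $\hat\omega_j^{1/2}g_\ee^{-1}$ and taking weak limits, we get
\begin{equation}\label{weak}
s_j^{1/2}\eta=L_j^*e_j\eta.
\end{equation}
Expand $\eta=\sum w_\beta\otimes f_\beta$ and $e_j\eta=\sum v_\beta\otimes f_\beta$ in an orthonormal basis $(f_\beta)$ of $e_jH$. Both $w_\beta$ and $R_jv_\beta$ lie in $g^{-1}K_j$, and $s_j^{1/2}$ maps both to $L_j^*v_\beta$. So they are equal, which proves (2).
\end{proof}

From now on we use these coordinates.

\begin{lemma}\label{system}
In the situation of Lemma \ref{limit}, suppose that $p$ has a nonzero null vector. Then $\EE R_j=1$ for all $j$. There are subspaces $E_j\subseteq\CC^m$ and centered $D_j\in M_m(L^2(\cM_j))$, with range in $E_j\otimes\cU_j$, such that every null vector satisfies
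\begin{equation}\label{rec}
q_j\eta=D_je_j\eta.
\end{equation}
The map
$$
\Lambda(\sigma)_j=\EE\Big[D_j\Big(\sum_{i\ne j}\sigma_i\Big)D_j^*\Big]\qquad\text{on }\ \bigoplus_j\operatorname{End}(E_j)
$$
and its adjoint $\Lambda^*$ have positive definite fixed points. One of the following holds:
\begin{itemize}
\item[(I)] $\CC^m=\bigoplus E_j$ and $K_j=\{v\colon v_j=D_j\sum_{i\ne j}v_i\}$;
\item[(II)] $E_j=V_j$ and $D_j=R_j-1$.
\end{itemize}
\end{lemma}
\begin{proof}
We first show that the conclusion holds, in the form (II), under the following condition.
\begin{itemize}
\item[$(*)$] For all $j$, $R_j\in L^2$ and $\EE R_j=1$. Moreover there are $\sigma_j\ge0$ such that $\rho_j=\sum_{i\ne j}\sigma_i$ is invertible and $\sigma_j=\EE[(R_j-1)\rho_j(R_j-1)]$.
\end{itemize}
The constant vectors in $K_j$ form the space $V_j^\perp$. Such a vector satisfies $R_js_jv=v$. Applying $\EE$ gives $s_jv=v$, so $R_jv=v$. Conversely $R_jv=v$ implies $v\in K_j$. Thus the selfadjoint operator $D_j=R_j-1$ kills exactly the constant vectors in $V_j^\perp$, and $\sigma_j$ has range $V_j$. The compressions of the $\rho_j$ to $V_j$ form a positive definite fixed point of $\Lambda^*$. Equation \eqref{rec} follows from Lemma \ref{limit}(2). Note also that, once $R_j\in L^2$ and $\EE R_j=1$, the equation in $(*)$ is solved by $\sigma_j=c_j$. By \eqref{gram} it is then also solved by $\sigma_j=[q_j\eta,q_j\eta]$ for every null vector $\eta$.

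The spaces $U_j=\ker s_j$ are mutually orthogonal, because $\sum c_j=1$. Let $U$ be their sum. For $v\in U\ominus U_j$ we have $s_jv=v$. Since $r_j$ is a projection with expectation $s_j$, this gives $r_jv=v$, so $L_jv-v\in U_j\otimes\cU_j$. Therefore $\dim(K_j\cap U)\ge\dim U-\dim U_j$ and $\delta_K(U)\le0$. By stability $U=0$ or $U=\CC^m$. If $U=0$, then $R_j=s_j^{-1/2}r_js_j^{-1/2}$, and $(*)$ holds with $\sigma=c$.

Let $U=\CC^m$. Then $c_j$ is the projection onto $U_j$, and $r_j=s_j$. So $L_j=s_j+y_j$, where $y_j=c_jy_js_j$ is centered, and $K_j$ is the graph of $y_j$. Let $\Lambda_0$ be the map $\Lambda$ built from $(U_j,y_j)$. Since $\EE R_j=s_j+\EE[y_jy_j^*]$, we have $\Lambda_0(c)\le c$. If $\Lambda_0^*$ has a positive definite fixed point, pairing with it gives $\Lambda_0(c)=c$, that is, $\EE R_j=1$.

Suppose that subspaces $U_j'\subseteq U_j$ satisfy $y_jU_i'\subseteq U_j'\otimes\cU_j$ for all $i\ne j$. As above, $\delta_K(\bigoplus U_j')\le0$, so their sum is $0$ or $\CC^m$. This applies to the ranges of a positive fixed point of $\Lambda_0$, and to the kernels of a positive fixed point of $\Lambda_0^*$. So nonzero positive fixed points of either map are positive definite.

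For a null vector $\eta$ put $\alpha_j=c_je_j\eta$. By \eqref{weak}, $s_jq_j\eta=y_j^*\alpha_j$. Hence $\alpha_i=\sum_{j\ne i}c_iy_j^*\alpha_j$, where the entries of the $j$th summand lie in $q_jH$. So $t_j=[\alpha_j,\alpha_j]$ is a fixed point of $\Lambda_0^*$.

Suppose that $t\ne0$ for some null vector. Then $t$ is positive definite and $\EE R_j=1$. The support of $e_j\eta$ and the range of $s_j$ together span $\CC^m$. As $R_js_j=L_j$, it follows that $R_j\in L^2$. Now $(*)$ holds with $\sigma_j=c_j+[q_j\eta,q_j\eta]$.

Otherwise all $\alpha_j$ vanish, for all null vectors. Then $\eta=L_je_j\eta$, which is \eqref{rec} with $E_j=U_j$ and $D_j=y_j$. A nonzero null vector gives a fixed point $[q_j\eta,q_j\eta]$ of $\Lambda_0$, necessarily positive definite. So the powers of $\Lambda_0$ are bounded, and the Ces\`aro limit of $(\Lambda_0^*)^n(1)$ is a nonzero positive fixed point of $\Lambda_0^*$. It is positive definite, and we are in case (I).
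\end{proof}

For each $j$ choose an orthonormal basis of $L^2(\cM_j)\ominus\CC$ consisting of elements $b_\alpha\in\cA_j$, and put $S_\alpha=b_\alpha e_j$. We let $\alpha$ run over all $d$ bases. The range of $S_\alpha$ lies under $q_j$, and $S_\alpha^*S_\beta=\delta_{\alpha\beta}e_j$. In any representation put $\Theta(t)=\sum_\alpha S_\alpha tS_\alpha^*$.

\begin{lemma}\label{shift}
Let $\eta,\eta'$ be null vectors of stable critical tuples, in the same representation.
\begin{enumerate}
\item If $[q_j\eta,q_j\eta']=0$ for all $j$, then $H_\eta\perp H_{\eta'}$.
\item On $H_\eta$ the commutant of $\cT$ is finite-dimensional. The means $\frac1n\sum_{k<n}\Theta^k(t)$ converge weakly for every $t\in B(H_\eta)$. Their limit defines a normal unital positive map $Z$ into this commutant.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cV$ be the span of the entries of the vectors $q_j\eta$. By \eqref{compress} and \eqref{rec}, this finite-dimensional space is invariant under all $q_j$ and $S_\alpha^*$. Let $H_0$ be the closed span of the vectors $S_{\alpha_1}\cdots S_{\alpha_k}v$, with $k\ge0$ and $v\in\cV$. It is invariant under the $q_j$, and \eqref{rec} shows that $H_0=L^2(\cM_j)\otimes e_jH_0$ for every $j$. Hence $H_0=H_\eta$, and $\Theta(1)=1$ on this space.

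Define $\cV'$ in the same way from $\eta'$. In an inner product of two spanning vectors we cancel the factors $S_\alpha^*S_\beta$ and move the remaining $S$'s to the other side. What is left is an inner product between $\cV$ and $\cV'$. This proves (1). If $T$ lies in the commutant, then $T\eta$ is a null vector. By (1), $T$ is determined by its compression to $\cV$.

The predual map $\varrho\mapsto\sum S_\alpha^*\varrho S_\alpha$ is a contraction on the trace class and preserves $B(\cV)$. A suitable power of it sends a rank one operator formed from two spanning vectors into $B(\cV)$. So its Ces\`aro means converge in norm on a dense subspace, and therefore everywhere. This gives the normal map $Z$, with $\Theta Z=Z$. A fixed point of $\Theta$ commutes with the $q_j$, and then with the $S_\alpha$. It therefore acts only on the second factor of $L^2(\cM_j)\otimes e_jH_\eta$, and commutes with $\cA_j$.
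\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $Y$ is not invertible, some state on $M_m(\cA)$ vanishes on it. Every such state extends to $M_m(\cT)$, so it is the vector state of a null vector. Thus (2) follows from Lemma \ref{limit}(3) and Lemma \ref{system}, and existence in (1) is clear.

We prove (3). By \eqref{gram} and \eqref{rec}, the maps $\gamma_j=[q_j\eta,q_j\eta']\colon E_j'\to E_j$ satisfy
\begin{equation}\label{mixed}
\gamma_j=\EE\Big[D_j\Big(\sum_{i\ne j}\gamma_i\Big)D_j'^*\Big].
\end{equation}
They are not all zero, by Lemma \ref{shift}. Let $\sigma'$ and $t$ be positive definite fixed points of $\Lambda'$ and $\Lambda^*$. For any solution $\gamma$ of \eqref{mixed} put $a_j=\gamma_j(\sigma_j')^{-1}$. Expanding the squares gives
$$
\sum_{i\ne j}\big\|t_j^{1/2}(D_ja_i-a_jD_j')(\sigma_i')^{1/2}\big\|_2^2=2\sum_j\Tr(t_ja_j\sigma_j'a_j^*)-2\Re\sum_j\Tr(t_j\gamma_ja_j^*)=0.
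$$
So $D_ja_i=a_jD_j'$ on $E_i'$ whenever $i\ne j$. Hence $a=\bigoplus a_j$ is a morphism $\tilde K'\to\tilde K$, where $\tilde K$ is the configuration on $\bigoplus E_j$ given by
$$
\tilde K_j=\Big\{v\colon v_j=D_j\sum_{i\ne j}v_i\Big\}.
$$
In case (I), $\tilde K=K$. In case (II) the defining condition reads $\iota v=R_j\sum_{i\ne j}v_i$. By Lemma \ref{schur} we then have
\begin{equation}\label{exact}
\iota\tilde K_j=K_j,\qquad\tilde K_j\cap N=K_j^\flat.
\end{equation}
Thus $\tilde K$ has $K^\flat$ as a subconfiguration, with quotient $K$. A nonzero $a$ therefore induces a nonzero morphism from $K'$ or $K'^\flat$ to $K$ or $K^\flat$. By Lemma \ref{schur} this is an isomorphism, which proves (3).

It remains to prove uniqueness in (1). Let $\eta_1,\eta_2$ be unit null vectors of $p$. In the direct sum of their representations put $\eta=\eta_1\oplus(-\eta_2)$ and $\eta'=\eta_1\oplus\eta_2$. We must show that
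$$
\Gamma(w)=[w\eta,\eta']
$$
vanishes for all $w\in\cA$. The tuple $\gamma_j=\Gamma(q_j)$ is a fixed point of $\Lambda$ with $\sum\Tr\gamma_j=0$. By the computation above, with $p'=p$, the fixed space of $\Lambda$ embeds linearly in the space of block diagonal endomorphisms $a$ of $\tilde K$. In case (I) these are scalar. So $\gamma$ is a multiple of a positive definite tuple and must be zero, and Lemma \ref{shift}(1) finishes the proof.

Consider case (II). If $\iota a|_N=0$, then $a$ induces an endomorphism of $K$ by \eqref{exact}, and this endomorphism is scalar. Since $\iota$ is injective on each $V_j$, $a$ itself is scalar. So the fixed space has dimension at most
$$
1+\dim\Hom(K^\flat,K)=1+\dim\Hom(K,K^\flat).
$$
A morphism $K\to K^\flat$ is a tuple of maps $J_j\colon\CC^m\to V_j$ with $\sum J_j=0$ and $R_jJ_jR_j=0$. It satisfies $\EE[D_j(-J_j)D_j]=J_j$, so it is a fixed point of $\Lambda$. These morphisms and the fixed point $c$ therefore span the fixed space. The trace condition shows that $\gamma$ is such a morphism. Consequently
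\begin{equation}\label{local}
\Gamma(1)=0,\qquad\Gamma(b)=-\EE[bR_j\gamma_jR_j]=0\quad(b\in\cA_j).
\end{equation}

To pass to longer words, put $\kappa(b)=\EE[bR_j]$ for centered $b\in\cA_j$. For a reduced word put $\kappa(b_1\cdots b_k)=\kappa(b_k)\cdots\kappa(b_1)$. Since $R_j$ is selfadjoint, $\kappa(w^*)=\kappa(w)^*$. Every null vector $\xi$ satisfies $e_jb\xi=\kappa(b)e_j\xi$. Using $e_jb=e_jbq_j$ and $q_j\le e_i$ for $i\ne j$, induction gives
$$
e_jw\xi=\kappa(w)e_j\xi\qquad\text{for every reduced word $w$ that begins in }\cA_j.
$$
Now let $wb$ be a reduced word with last letter $b\in\cA_j$ and $w$ nonempty. Then $q_jw^*\eta'=\kappa(w)^*q_j\eta'$, and therefore
\begin{align*}
\Gamma(we_jb)&=\kappa(b)\Gamma(we_j)=\kappa(b)\big(\Gamma(w)-\Gamma(q_j)\kappa(w)\big),\\
\Gamma(wq_jb)&=\Gamma(q_jb)\kappa(w)=\big(\Gamma(b)-\kappa(b)\Gamma(e_j)\big)\kappa(w).
\end{align*}
Adding the two lines,
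$$
\Gamma(wb)=\kappa(b)\Gamma(w)+\big(\Gamma(b)-\kappa(b)\Gamma(1)\big)\kappa(w).
$$
By \eqref{local} and induction, $\Gamma$ vanishes on all reduced words, and hence on $\cA$.
\end{proof}

\section{Applications}

Let $x_1,\dots,x_d$, $d\ge2$, be free bounded variables whose laws $\mu_j$ have no atoms. We consider two settings.
\begin{itemize}
\item[(S)] The $x_j$ are selfadjoint, and $\cR$ is the free algebra $\CC\langle x_1,\dots,x_d\rangle$.
\item[(U)] The $x_j$ are unitary, and $\cR$ is the group algebra $\CC[\FF_d]$.
\end{itemize}
Let $\cR_j$ be the principal ideal domain $\CC[x_j]$, respectively $\CC[x_j^{\pm1}]$. We use the same letter for an element of $\cR$ and for the operator it defines. To allow additional observables, let $\cA_0$ be any separable unital $C^*$-algebra free from the $x_j$. We apply Section 2 to $\cA_0,C^*(x_1),\dots,C^*(x_d)$, always with $p_0=0$.

We call the laws \emph{regular} if $\int|t-\alpha|^{-2}d\mu_j(t)=\infty$ for every $j$ and every $\alpha\in\operatorname{supp}\mu_j$. Semicircular laws and Haar measure on the circle are regular.

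We need some facts from factorization theory. Two square matrices $T,T'$ over $\cR$ are \emph{similar}, or stably associated, if $T\oplus1=U(T'\oplus1)V$ with $U,V$ invertible over $\cR$ and identity blocks of suitable sizes. An $m\times m$ matrix is \emph{full} if it does not factor through a smaller size. The ring $\cR$ is a free ideal ring \cite{Cohn,Lewin}, so the following hold \cite[Sections 0.5 and 3.2]{Cohn}.
\begin{itemize}
\item Every nonzero nonunit of $\cR$ is a product of irreducible elements.
\item Similarity preserves fullness. Full matrices are similar if and only if their cokernels are isomorphic.
\item A matrix similar to an irreducible element is not a product of two noninvertible square matrices.
\end{itemize}
In setting (S), a nonconstant polynomial is \emph{composite} if it equals $f(Q)$ with $Q\in\cR$, $f\in\CC[t]$ and $\deg f\ge2$. Vol\v{c}i\v{c}'s free Bertini theorem \cite[Theorem 3.2]{Volcic} states that if a nonconstant $Q$ is not composite, then $Q-z$ is irreducible for all but finitely many $z\in\CC$.

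\subsection{Eigenstates of polynomials}

Call $P\in\cR$ \emph{critical} if it has no inverse in $L^2$, that is, if $\tau((\ee+P^*P)^{-1})\to\infty$ as $\ee\downarrow0$.

\begin{theorem}\label{poly}
Assume setting {\rm(S)} or {\rm(U)}.
\begin{enumerate}
\item An irreducible critical $P\in\cR$ has exactly one eigenstate $\varphi_P$ on $\cA$. This state is pure and is given by \eqref{formula}.
\item Suppose that the laws are regular. Then every irreducible $P$ is either critical or invertible in $\cA$. Every product $P$ of $n$ irreducible elements satisfies \eqref{count}.
\item Let $P,P'$ be irreducible and critical, and not similar to any $x_j-\alpha$, $\alpha\in\CC$. If $P'$ is similar to neither $P$ nor $P^*$, then $\varphi_P$ and $\varphi_{P'}$ are inequivalent, and any extensions of them to states on $\cT$ are disjoint.
\end{enumerate}
\end{theorem}

For semicircular variables, the first assertion of (2) is a theorem of Miyagawa \cite{Miyagawa}.

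Call a square matrix $T$ \emph{separated} if its rows are divided into blocks $T_j$, possibly empty, with entries in $\cR_j$. If each $T_j$ is right invertible over $\cR_j$, then
$$
p_j=T_j^*(T_jT_j^*)^{-1}T_j
$$
is a projection over $C^*(x_j)$ with the same kernel as $T_j$. Moreover $T^*T$ lies between two positive multiples of $\sum p_j$. If in addition $p$ is stable, we call $T$ \emph{stable}.

\begin{lemma}\label{reduce}
Every nonzero $P\in\cR$ is similar to a product of matrices, each of which is invertible, or similar to some $x_j-\alpha$, or similar to a stable matrix.
\end{lemma}
\begin{proof}
The usual linearization by elementary row and column operations makes $P$ similar to a sum $\ell_1+\dots+\ell_d$, where $\ell_j$ is a square matrix over $\cR_j$. This sum is similar to the separated matrix
$$
\begin{pmatrix}\ell_1&1&\cdots&1\\ \ell_2&-1&&\\ \vdots&&\ddots&\\ \ell_d&&&-1\end{pmatrix}.
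$$
We factor an arbitrary full separated matrix $T$ by induction on its size $m$. By fullness, $T_j$ has independent rows over the field of fractions of $\cR_j$. Its Smith form shows that $T_j=F_jT_j'$, where $T_j'$ is right invertible and $F_j$ is a product of invertible matrices and matrices $(x_j-\alpha)\oplus1$. So we may assume that every $T_j$ is right invertible.

If $T$ is not stable, there is a subspace $U$ of dimension $0<r<m$ such that the ranks $n_j$ of the operators $T_j|_U$ have sum at most $r$. Since $\mu_j$ has no atoms, $n_j$ is also the rank over the field of fractions. Take $U$ as the span of the first $r$ coordinates. After row operations over $\cR_j$, only $n_j$ rows of $T_j$ are nonzero in the first $r$ columns. Fullness forces $\sum n_j=r$. After reordering the rows,
$$
T=\begin{pmatrix}T'&*\\0&T''\end{pmatrix}=\begin{pmatrix}1&0\\0&T''\end{pmatrix}\begin{pmatrix}1&*\\0&1\end{pmatrix}\begin{pmatrix}T'&0\\0&1\end{pmatrix},
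$$
where $T'$ and $T''$ are full, separated and smaller.
\end{proof}

Together with Proposition \ref{bounds}, the lemma recovers the fact that nonzero elements of $\cR$ have no kernel in $L^2(\cM)$.

\begin{proof}[Proof of Theorem \ref{poly}]
If $P$ is irreducible, exactly one factor in Lemma \ref{reduce} is noninvertible. So $P$ is similar to a matrix $T$ which is stable or equal to some $x_j-\alpha$. In every representation, the kernels of $P$ and $T$ are identified by fixed matrices over $\cR$. Hence uniqueness of the eigenstate passes between $P$ and $T$, as do criticality and invertibility.

If $T$ is stable, uniqueness is Theorem \ref{main}(1). Let $T=x_j-\alpha$, and let $\xi$ be a unit vector in a representation of $\cT$ with $x_j\xi=\alpha\xi$. For continuous $f$ with $f(\alpha)=1$, \eqref{compress} gives
$$
\|e_j\xi\|^2=\|e_jf(x_j)\xi\|^2\le\int|f|^2d\mu_j.
$$
The infimum over such $f$ is zero, so $\xi\in q_jH$. A reduced word which neither begins nor ends in $\cA_j$ maps $q_jH$ into $e_jH$, and letters from $\cA_j$ act on $\xi$ as scalars. So $\langle w\xi,\xi\rangle=0$ for each reduced word with a letter outside $\cA_j$. This determines the state.

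The eigenstates form a face of the state space, so a unique eigenstate is pure. The states on the right of \eqref{formula} take a value at most $1/\tau((\ee+P^*P)^{-1})$ at $P^*P$. All their limit points are therefore eigenstates. This proves (1).

Suppose that the laws are regular. For $T=x_j-\alpha$ the first assertion of (2) is the definition. For stable $T$, view $p_j$ as a smooth matrix function on the line or the circle. If $s\ge0$ and $s+p_j(\alpha)$ kills a unit vector $v$, where $\alpha\in\operatorname{supp}\mu_j$, then $v^*(s+p_j(t))v=O(|t-\alpha|^2)$. So $(s+p_j)^{-1}$ is not integrable. Thus $p$ is regular and Theorem \ref{main}(2) applies.

It follows that an irreducible $P$ has at most one eigenstate. Unit vectors in irreducible representations define the same state only if a unitary intertwiner maps one to the other. So the sum in \eqref{count} is at most $1$. The general case follows from $\dim\ker(AB)\le\dim\ker A+\dim\ker B$.

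For (3), let $T,T'$ be stable matrices similar to $P,P'$. Suppose that the conclusion fails. Then $T$ and $T'$ have null vectors in one representation of $\cT$ with $H_\eta\not\perp H_{\eta'}$. For nondisjoint states on $\cT$ this is seen by applying a nonzero intertwiner. For equivalent states on $\cA$, one embeds their common representation in a representation of $\cT$. By Theorem \ref{main}(3), one of $K,K^\flat$ is isomorphic to one of $K',K'^\flat$.

To a configuration $K$ on $V$ attach the functor on left $\cR$-modules
$$
M\longmapsto\bigcap_{j=1}^d\big(K_j\cap(V\otimes\cR_j)\big)M\ \subseteq\ V\otimes M.
$$
Isomorphic configurations give isomorphic functors. For the configuration of $T$ the value is the kernel of $T$ on $M^m$, because each $T_j$ is split surjective. For $K^\flat$, note that $T_j^*$ is split injective and that $N\to V_j$ is onto by Lemma \ref{schur}. So the value consists of the tuples $(T_j^*u_j)_j$ with sum zero, and is naturally the kernel of $T^*$ on $M^m$. These two functors are represented by the cokernels of $T$ and $T^*$. By Yoneda's lemma, $P'$ is similar to $P$ or to $P^*$, a contradiction.
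\end{proof}

\begin{remark}
In setting (U), a nonzero element $P=\sum\alpha_jx_j-z$ is irreducible or a unit. To see this, grade the domain $\cR$ by total exponent. If $z\ne0$, one factor in any factorization of $P$ is homogeneous. It divides $z$, so it is a unit. If $z=0$ and, say, $\alpha_1\ne0$, apply the same argument to $x_1^{-1}P$ in the basis $x_1,x_1^{-1}x_2,\dots,x_1^{-1}x_d$. So Theorem \ref{poly} contains the uniqueness conjectured in \cite{Pa2}.
\end{remark}

\subsection{Eigenvectors of random matrices}

Let $y$ be a finite tuple generating $\cA_0$. Let $(X^{(n)},Y^{(n)})$ be tuples of matrices, the $X_j^{(n)}$ being Hermitian in setting (S) and unitary in setting (U). We assume that, for every $*$-polynomial $A$,
\begin{equation}\label{strong}
\limsup_{n\to\infty}\|A(X^{(n)},Y^{(n)})\|\le\|A(x,y)\|.
\end{equation}
This is part of strong convergence. It holds almost surely for independent GUE matrices \cite{HT}, for Wigner matrices with finite fourth moment \cite{Anderson}, for Haar unitary matrices \cite{CM}, and for uniform permutation matrices on the orthogonal complement of the constants \cite{BoC}. GUE and Haar unitary matrices may be accompanied by any strongly convergent deterministic tuple $Y^{(n)}$ \cite{Male,CM}.

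\begin{cor}\label{que}
Assume \eqref{strong}. Let $Q\in\cR$ and $z\in\CC$ be such that $Q-z$ is irreducible. Suppose that the laws are regular or that $Q-z$ is critical. If $\psi_n$ are unit vectors with $\|(Q(X^{(n)})-z)\psi_n\|\to0$, then for every $*$-polynomial $A$,
$$
\big\langle A(X^{(n)},Y^{(n)})\psi_n,\psi_n\big\rangle\longrightarrow\varphi_{Q-z}\big(A(x,y)\big).
$$
If $A$ involves only $y$, the limit is $\tau(A(y))$.
\end{cor}
\begin{proof}
By \eqref{strong}, every limit point of these vector states defines a state on $\cA$. It is an eigenstate of $Q-z$, so Theorem \ref{poly} applies. The last assertion follows from \eqref{formula} and freeness.
\end{proof}

The sequence $\psi_n$ is arbitrary. So for a non-composite polynomial in Wigner matrices, or in Ginibre matrices and their adjoints, a single event of probability one covers all sequences of eigenvectors whose eigenvalues converge to a point outside a fixed finite set. Irreducibility cannot be dropped: for a standard semicircular $x_1$, the polynomial $x_1^2-1$ has two pure eigenstates.

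\begin{remark}
Theorem \ref{main} also applies directly to operators with atoms and to non-normal operators. Let $a\in\cA_1$ and $b\in\cA_2$ be arbitrary elements of free algebras. Consider the matrix with rows $(a,-1)$ and $(z-b,-1)$, which is similar to $a+b-z$. Its configuration is stable exactly when
$$
\dim\ker(a-\lambda)+\dim\ker(z-b-\lambda)<1\qquad\text{for all }\lambda\in\CC.
$$
If this holds and $a+b-z$ has no inverse in $L^2$, then $a+b-z$ has exactly one eigenstate. The conclusion of Corollary \ref{que} follows for strongly convergent models $A_n+U_nB_nU_n^*$.
\end{remark}

\subsection{The von Neumann algebra of a selfadjoint polynomial}

\begin{theorem}\label{bergman}
Assume setting {\rm(S)} with arbitrary atomless laws, and let $\cM=W^*(x_1,\dots,x_d)\cong L(\FF_d)$.
\begin{enumerate}
\item If $Q=Q^*$ is nonconstant and not composite, then $W^*(Q)$ is maximal abelian and maximal amenable in $\cM$.
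\item Every nonconstant $P=P^*$ in $\cR$ equals $f(Q)$ for such a $Q$, and $\{P\}'\cap\cM=W^*(Q)$.
\item Let $Q_1,Q_2$ be as in {\rm(1)}, each involving at least two variables. Then $W^*(Q_1)$ and $W^*(Q_2)$ are unitarily conjugate in $\cM$ if and only if $Q_2a=a(\alpha Q_1+\beta)$ for some nonzero $a\in\cR$ and some $\alpha,\beta\in\RR$, $\alpha\neq0$.
\end{enumerate}
\end{theorem}

We derive this from a criterion which is valid in both settings, and with any $\cA_0$.

\begin{prop}\label{criterion}
Let $Q=Q^*\in\cR$. Suppose that, for real $\lambda$ outside a countable set, the elements $Q-\lambda$ are irreducible, pairwise not similar, and not similar to any $x_j-\alpha$. Then $W^*(Q)$ is maximal abelian and maximal amenable in $\cM$.
\end{prop}
\begin{proof}
The law $\mu$ of $Q$ has no atoms. Like every probability measure on $\RR$, it satisfies $\liminf_{r\to0}\mu([\lambda-r,\lambda+r])/r>0$ at $\mu$-almost every $\lambda$. At such points $Q-\lambda$ is critical. So on a Borel set of full measure the states $\varphi_\lambda=\varphi_{Q-\lambda}$ are defined, and Theorem \ref{poly}(3) applies to any two of them.

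Let $\omega$ be a positive functional on $\cM$ or on $B(L^2(\cM))$ which is normal on $W^*(Q)$ and $W^*(Q)$-central. Let $\nu\ll\mu$ be the distribution of $Q$ under $\omega$. For $t\ge0$ and bounded Borel $f\ge0$ we have $0\le\omega(f(Q)t)\le\|t\|\int f\,d\nu$. By the Radon--Nikodym theorem and separability, there is a Borel family of states $\omega_\lambda$ on $\cA$, respectively on $\cT$, with
\begin{equation}\label{disint}
\omega(f(Q)t)=\int f(\lambda)\,\omega_\lambda(t)\,d\nu(\lambda).
\end{equation}
Taking $t=Q$ and $t=Q^2$ shows that $\omega_\lambda((Q-\lambda)^2)=0$. Hence $\omega_\lambda|_{\cA}=\varphi_\lambda$ almost everywhere, and $\omega|_{\cA}$ is determined by $\nu$.

Let $b\ge0$ in $\cM$ commute with $Q$, and let $b_0$ be its conditional expectation onto $W^*(Q)$. The functionals $\tau(b\,\cdot)$ and $\tau(b_0\,\cdot)$ have the same $\nu$. So $b=b_0$, and $W^*(Q)$ is maximal abelian.

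Now let $W^*(Q)\subseteq\cN\subseteq\cM$ with $\cN$ amenable. Compress $B(L^2(\cM))$ to $L^2(\cN)$, apply a conditional expectation onto $\cN$, and then apply $\tau$. This gives an $\cN$-central state $\omega$ on $B(L^2(\cM))$ which extends $\tau$. For a Borel set $I\subseteq\RR$ put $\omega_I=\int_I\omega_\lambda\,d\mu$. We claim that $\omega_I$ and $\omega_{I^c}$ are disjoint functionals on $\cT$.

Disjointness of the individual states $\omega_\lambda$ does not suffice for this, so we use Lemma \ref{shift}. Let $\pi_\lambda$ be the GNS representation of $\omega_\lambda$, and let $\pi=\int^\oplus\pi_\lambda\,d\mu$. Discard a null set, so that each $\pi_\lambda$ is of the form $H_\eta$. Let $Z_\lambda$ be its map from Lemma \ref{shift}(2). As $\Theta$ preserves $\pi_\lambda(\cT)''$, the map $Z_\lambda$ sends this algebra into its finite-dimensional center. Composing with the characters of the center, we obtain a finite set $F_\lambda$ of states on $\cT$ which are normal in $\pi_\lambda$. By Theorem \ref{poly}(3), the sets $F_\lambda$ are pairwise disjoint.

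Choose a dense sequence $(t_k)$ in the selfadjoint part of $\cT$, and identify a state with its sequence of values in $\RR^{\mathbb N}$. By dominated convergence, the Ces\`aro means of $\Theta^n(\pi(t_k))$ converge weakly to
$$
z_k=\int^\oplus Z_\lambda(\pi_\lambda(t_k))\,d\mu(\lambda).
$$
So $z_k$ belongs to the center of $\pi(\cT)''$. In the cyclic vector of $\pi_\lambda$, the joint distribution $\nu_\lambda$ of $(z_k)_k$ is carried by $F_\lambda$ and is a Borel function of $\lambda$. The Borel set $\{(\lambda,r)\colon\nu_\lambda(\{r\})>0\}$ thus projects injectively to $\RR^{\mathbb N}$. By the Lusin--Souslin theorem, the image of its part over $I$ is Borel. The corresponding spectral projection of $(z_k)_k$ is central, supports $\omega_I$, and is annihilated by $\omega_{I^c}$. This proves the claim.

Let $\xi$ be the GNS vector of $\omega$, let $\chi=1_I(Q)$, and let $u\in\cN$ be unitary. By centrality and \eqref{disint}, the vectors $\chi u\xi$ and $(1-\chi)\xi$ induce $\omega_I$ and $\omega_{I^c}$ on $\cT$. By the claim they generate orthogonal subrepresentations. In particular $\tau((1-\chi)a\chi u)=0$ for all $a\in\cA$, so $\chi u(1-\chi)=0$. As $I$ is arbitrary, $u$ commutes with $Q$. Hence $u\in W^*(Q)$ and $\cN=W^*(Q)$.
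\end{proof}

\begin{proof}[Proof of Theorem \ref{bergman}]
Similar nonconstant polynomials $P,P'$ have the same degree \cite[Lemma 2.2]{Volcic}. They also satisfy
\begin{equation}\label{dets}
\det P(X)=\alpha^n\det P'(X)\qquad(X\in M_n(\CC)^d,\ n\ge1)
\end{equation}
for some $\alpha\ne0$, since an invertible matrix over $\cR$ has constant determinant on $M_n(\CC)^d$. For large $n$, the determinant of a nonzero polynomial does not vanish identically \cite[Lemma 2.2]{HKV}. Comparing the terms of top degree in \eqref{dets}, we see that $\alpha$ is determined by the leading homogeneous parts of $P$ and $P'$.

If $Q$ is an affine function of one variable, (1) is Popa's theorem \cite{Popa}. Otherwise $Q-\lambda$ is not similar to any $x_j-\alpha$, by the equality of degrees and \eqref{dets} with $n=1$. If $Q-\lambda$ and $Q-\lambda'$ are similar, the constant in \eqref{dets} is $1$, and the case $n=1$ gives $\lambda=\lambda'$. So (1) follows from the free Bertini theorem and Proposition \ref{criterion}.

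By Bergman's theorem \cite{Bergman}, the centralizer of $P$ in $\cR$ is $\CC[Q]$ for some $Q$, necessarily non-composite. It is closed under the involution, so $Q^*$ is an affine function of $Q$, and we may take $Q=Q^*$. Write $P=f(Q)$ and $\cN=\{P\}'\cap\cM$. Partition $\RR$ into finitely many intervals on which $f$ is injective. For each corresponding spectral projection $\chi$ of $Q$, the algebra $\chi\cN\chi$ commutes with $Q$, so it is abelian by (1). Hence $\cN$ is of type I. It is therefore amenable, and (1) gives $\cN=W^*(Q)$.

If $Q_2a=a(\alpha Q_1+\beta)$ with $a\neq0$, then $a$ has no kernel, and its polar part is a unitary conjugating $\alpha Q_1+\beta$ to $Q_2$. Conversely, suppose that $uW^*(Q_1)u^*=W^*(Q_2)$. Then $uQ_1u^*=\theta(Q_2)$ for an isomorphism $\theta$ of the two spectral measure spaces. By \eqref{disint} with $\omega=\tau$, diagonalizing right multiplication by $Q_i$ decomposes the left $\cA$-module $L^2(\cM)$ into the GNS representations of the states $\varphi_{Q_i-\lambda}$. Right multiplication by $u$ intertwines the two decompositions. So $\varphi_{Q_2-\lambda}$ and $\varphi_{Q_1-\theta(\lambda)}$ are equivalent for almost every $\lambda$.

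By Theorem \ref{poly}(3), $Q_2-\lambda$ and $Q_1-\theta(\lambda)$ are then similar. They satisfy \eqref{dets} with $\alpha$ independent of $\lambda$. The case $n=1$, $X=0$ gives $\lambda=\alpha\theta(\lambda)+\beta$ for a constant $\beta$, and this forces $\alpha,\beta\in\RR$. Thus
$$
\det(Q_2(X)-\lambda)=\det(\alpha Q_1(X)+\beta-\lambda)
$$
for infinitely many $\lambda$, hence for all $\lambda$. By \cite[Corollary 4.4]{Volcic}, two polynomials with the same eigenvalues at every tuple of matrices are intertwined by a nonzero polynomial. This proves (3).
\end{proof}

We end with two examples. The polynomial $dcd+d^2cd^2$ of \cite{BSTV} has degree one in $c$, so it is not composite. For any free selfadjoint $c$ and $d$ without atoms, it therefore generates a maximal abelian, maximal amenable subalgebra of $W^*(c,d)$. At almost every energy, Corollary \ref{que} describes all eigenvectors of all its strongly convergent matrix models.

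In setting (U), consider the anisotropic Laplacian
$$
Q=\sum_j\big(\alpha_jx_j+\bar\alpha_jx_j^{-1}\big),\qquad\alpha_1\alpha_2\ne0.
$$
Grade $\cR$ by the exponent sum of $x_1$, and recall that its units are the nonzero multiples of group elements. In a factorization of $Q-\lambda$, the extreme homogeneous components of both factors are units. If neither factor is a unit, each has exactly two terms, and $Q-\lambda$ has at most four. So $Q-\lambda$ is irreducible for $\lambda\ne0$. Similar elements agree up to a monomial factor after abelianization, which gives the other two hypotheses of Proposition \ref{criterion}. Hence $W^*(Q)$ is maximal amenable in $L(\FF_d)$. Haar unitaries with $\alpha_1=\dots=\alpha_d=1$ give the radial subalgebra of \cite{CFRW}.

\end{document}
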